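# Proof of avoided criticality for quantum motion in a Gaussian random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Renormalization group calculations predict that the density of states of a Weyl fermion, or of a Schrödinger particle above four dimensions, is singular at a critical disorder strength. Instanton calculations indicate that rare regions round off this singularity, but they are restricted to weak disorder. We prove that the singularity is absent at every disorder strength $\lambda$. For Dirac and Schrödinger operators in any dimension with a smooth Gaussian potential, the averaged Green's function is analytic in momentum, energy and $\lambda$, and decays exponentially in space. The density of states is strictly positive and jointly analytic in energy and $\lambda$. At a weakly disordered Weyl node, the correlation length and the inverse density of states both lie between $e^{c/\lambda}$ and $e^{C/\lambda}$, so each is bounded above and below by powers of the other.

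---

Forty years ago Fradkin [1] argued that a random potential fills the node of a three-dimensional Dirac fermion only when its strength exceeds a critical value. The same critical point was later found for any dispersion $p^\alpha$ in dimension $d>2\alpha$. Examples are the Schrödinger equation at $d>4$ [2] and chains with long-range hopping [3]. Rare fluctuations of the potential are missed by these calculations. They produce states at the node [4], and simulations show a crossover in place of the transition [5].

Gurarie [6] explained the crossover by summing a Coulomb gas of instantons. Screening in this gas gives the averaged Green's function a finite correlation length $\ell\sim\rho(0)^{-1/\alpha}$, where $\rho(0)$ is the density of states produced by the rare regions. His calculation is made for the Schrödinger equation at small disorder. It is carried over to other dispersions by analogy, and to the critical disorder by extrapolation.

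Later work concentrated on $\rho(0)$. Buchhold, Diehl and Altland [7] argued that it vanishes at a Weyl node after all; see Ref. [8] for a review. Wilson [9] recently evaluated the instanton and its fluctuation determinant, and found $\rho(0)\propto\lambda^{-2}e^{-s^*/\lambda}$, in agreement with numerics. This is again a weak-disorder expansion, and a nonzero $\rho(0)$ does not exclude a singularity at larger $\lambda$. Rigorous results give a bounded and positive density of states on the lattice [10], and a locally bounded one for Gaussian Schrödinger operators in the continuum [11]. The published proofs of higher regularity that we know in $d>1$ need strong disorder, localization or a special distribution [12,13]. They do not reach the critical point.

Here we prove that criticality is avoided, with no restriction on the disorder strength. Consider, in any dimension $d$,

$$H=H_0+\sqrt\lambda\,V,\qquad H_0=h(-i\nabla).\tag{1}$$

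We treat three dispersions:

- **Dirac:** $h=\sum_i\Gamma_ip_i$, with anticommuting Hermitian $\Gamma_i$ and $\Gamma_i^2=1$, so $\alpha=1$. This includes the Weyl cone $\sigma\cdot p$.
- **Schrödinger:** $h=p^2$, so $\alpha=2$.
- **Long-range:** $h=|p|^\alpha$, or $h=\operatorname{sgn}(p)|p|^\alpha$ in $d=1$, with $0<\alpha<1$.

The potential is $V=k*W$, where $W$ is white noise and $k$ is a real Schwartz function with $\int k\ne0$. Its covariance $K$ has $\hat K=|\hat k|^2$. The common choice $K=e^{-x^2}$ is of this form.

The average of $G=(H-z)^{-1}$ is a function of momentum, $\bar G(p,z,\lambda)=[h(p)-z-\Sigma]^{-1}$. The spectral function and the density of states are

$$\mathcal A=\frac1\pi\operatorname{Im}\bar G(p,E+i0,\lambda),\qquad \rho(E,\lambda)=\int\frac{d^dp}{(2\pi)^d}\operatorname{tr}\mathcal A .$$

Fix an arbitrarily large $\lambda_1$. Positive constants $c,C$ depend only on $h$, $k$ and $\lambda_1$. Put $\mathcal E=1+|E|$ in the Schrödinger case and $\mathcal E=1$ otherwise.

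**Theorem 1.** *Let $E$ be real, $0<\lambda\le\lambda_1$ and $\gamma=e^{-C\mathcal E/\lambda}$.*

*(a) $\bar G(p,z,\lambda')$ continues from $\operatorname{Im}z>0$ to a holomorphic function on $|z-E|<\gamma$, $|\lambda'-\lambda|<\gamma$, with norm at most $1/\gamma$ for all $p$. In the Dirac and Schrödinger cases this holds jointly in $p$ on the tube $|\operatorname{Im}p|<\gamma$.*

*(b) For real $p$, both $\mathcal A$ and $\operatorname{Im}\Sigma$ are at least $\exp[-C(1+E^2+\|h(p)\|^2)/\lambda]$.*

*(c) $\rho$ is real analytic on $\mathbb R\times(0,\infty)$, and $\rho\ge\exp[-C(1+E^2)/\lambda]$.*

Thus no derivative of $\rho$ with respect to energy or disorder diverges at any $\lambda>0$.

Define the correlation length $\ell$ as the infimum of those $L$ for which $\bar G(p,E+i0,\lambda)$ is holomorphic and bounded by $L$ on $|\operatorname{Im}p|<1/L$. The averaged Green's function between convex regions a distance $r$ apart then has norm at most $\ell e^{-r/\ell}$. For a screened propagator $[\sigma\cdot p-i\mu]^{-1}$, the definition gives $\ell=2/\mu$. By (a), $\ell\le e^{C\mathcal E/\lambda}$ in the Dirac and Schrödinger cases. At a Weyl node this bound has the correct order.

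**Theorem 2.** *For $h=\sigma\cdot p$ in $d=3$, $E=0$ and small $\lambda$,*

$$e^{c/\lambda}\le\ell\le e^{C/\lambda},\qquad e^{-C/\lambda}\le\rho(0)\le e^{-c/\lambda}.\tag{2}$$

*Hence $\rho(0)^{-c/C}\le\ell\le\rho(0)^{-C/c}$.*

The proof of Theorem 1 starts from Wegner's shift of the potential into the complex plane [10], used for continuum Gaussian fields in Ref. [14]. The shift damps the wave, but its cost grows exponentially with the volume. We remove this cost by changing the scalar product on functions of the disorder, and show that some damping survives. Treating the disorder as a set of oscillators and seeking a positive commutator [15] was proposed by Duerinckx and Shirley [16]. Combining a partial damping with a second commutator follows the idea of hypocoercivity [17].

We need two representations. The first, derived in Appendix A, splits the potential into independent cells:

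$$\sqrt\lambda\,V=g\sum_{j\in\mathbb Z^d}X_j,\qquad X_j=\omega_jb_j+U_j,\qquad |X_j|\le\nu_jb_j .\tag{3}$$

Here $g$ is a constant multiple of $\sqrt\lambda$, and $\omega_j$ is a standard Gaussian variable. The random function $U_j$ is independent of $\omega_j$, and $\nu_j\ge1$ is a random number with Gaussian tails. The functions $b_j(x)=b(x-j)>0$ satisfy

$$\sum_jb_j=1,\qquad\sum_jb_j^2=c_b>0,\qquad\sum_j\|b_j^{-1/2}[H_0,b_j]u\|^2\le C\mathcal N(u),\tag{4}$$

where $\mathcal N(u)=\|u\|^2+\|\nabla u\|^2$ in the Schrödinger case and $\mathcal N(u)=\|u\|^2$ otherwise.

Let $\mathcal K$ be the Hilbert space of square-integrable functions of the random variables of one cell. Let $|n\rangle$ be the normalized Hermite polynomials in $\omega$, and let $\Pi=|0\rangle\langle0|$ be the average over $\omega$.

The second representation is derived in Appendix B. Take $0<\epsilon\le1$ and $\theta=e^{-C_0/\epsilon}$, with $C_0$ a large constant. There are a unit vector $e\in\mathcal K$, with $\|e-1\|\le\epsilon$ and $\|\nu e\|\le C$, and operators $T_j(x)$ on the $j$th copy of $\mathcal K$, such that

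$$-\operatorname{Im}T_j\ge\theta b_j\left(1-\Pi_j+\tfrac{\epsilon}{2}\nu_j-C_1\epsilon\right),\qquad\|\nu_j^{-1/2}(T_j-X_j)\nu_j^{-1/2}\|\le\epsilon b_j .\tag{5}$$

The constant $C_1$ does not depend on $\epsilon$. These operators reproduce the disorder average exactly, in the following sense.

Keep the random cells in a finite set $\Lambda$, and replace each remaining cell by the weak absorber $-2i\theta b_j$. Call the resulting resolvent $G_\Lambda$. For $j\notin\Lambda$ put $T_j=-2i\theta b_j$, $X_j=\Pi_j=0$ and $\nu_j=1$, so that Eq. (5) still holds. With $T=\sum_jT_j$, $g>0$ and $\operatorname{Im}z>0$,

$$\langle\phi,\mathbb E\,G_\Lambda\,\psi\rangle=\langle\phi\otimes e^{\otimes\Lambda},\,\mathcal G\,\psi\otimes e^{\otimes\Lambda}\rangle,\qquad\mathcal G=(H_0+gT-z)^{-1}.\tag{6}$$

Let $\mathcal D$ consist of the vectors $f$ with $\|\nu_jf\|<\infty$ for all $j\in\Lambda$. The operator $\mathcal G$ is bounded and maps $\mathcal D$ into $\mathcal D\cap\operatorname{Dom}H_0$, which justifies the manipulations below.

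We now estimate $\mathcal G$ uniformly in $\Lambda$ and in small $\operatorname{Im}z$. Put

$$\mathcal R=\sum_jb_j\nu_j\ge1,\qquad\|u\|_\pm=\|\mathcal R^{\pm1/2}u\|,\qquad X=\sum_jX_j .$$

Equations (3), (5) and the Cauchy–Schwarz inequality give

$$\|(T-X)u\|_-\le\epsilon\|u\|_+,\qquad\|Tu\|_-\le2\|u\|_+ .\tag{7}$$

Let $z=E+i\eta$ with $0<\eta\le g\epsilon$. For nonzero $f\in\mathcal D$ write

$$u=\mathcal Gf,\qquad J=\operatorname{Im}\langle f,u\rangle,\qquad m=\|u\|_+^2,\qquad y=\sum_j\|b_j^{1/2}(1-\Pi_j)u\|^2 .$$

The quantity $y$ measures how strongly the oscillators near the particle are excited. Taking the imaginary part of $\langle u,(H_0+gT-z)u\rangle$ and using Eq. (5), we find

$$J\ge g\theta\left(y+\tfrac\epsilon2m-C_1\epsilon\|u\|^2\right).\tag{8}$$

So excited oscillators absorb the wave, at the price of a gain that is smaller by a factor of order $\epsilon$.

Next we show that the particle cannot avoid exciting them. Define

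$$\tau=i\big(|0\rangle\langle1|-|1\rangle\langle0|\big),\qquad Y=\sum_{j\in\Lambda}b_j\tau_j .$$

Since $\tau_j\mathcal R\tau_j\le C\mathcal R$ and $\sum_jb_j=1$, we have $\|Yu\|_+\le C\|u\|_+$. Direct calculation gives

$$i[\omega,\tau]=2|0\rangle\langle0|-2|1\rangle\langle1|+\sqrt2\big(|2\rangle\langle0|+|0\rangle\langle2|\big)\ \ge\ 1-3(1-\Pi).$$

Therefore $\langle u,i[X,Y]u\rangle\ge c_b\|u\|^2-3y$. Cells outside $\Lambda$ may be included in this bound, because for them it reads $0\ge-2b_j^2$.

The operator $\tau_j$ only connects the range of $\Pi_j$ with the range of $1-\Pi_j$. Equation (4) thus gives $|\langle u,i[H_0,Y]u\rangle|\le C\sqrt{y\,\mathcal N(u)}$. Finally,

$$\langle u,i[H_0+gX,Y]u\rangle=2\operatorname{Im}\langle Yu,\;f+i\eta u-g(T-X)u\rangle .$$

Together with Eq. (7), these facts yield

$$c_b\|u\|^2\le3y+\frac Cg\sqrt{y\,\mathcal N(u)}+\frac2g|\langle Yu,f\rangle|+C\epsilon m .\tag{9}$$

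**Lemma.** *Let $L\ge1$, $\epsilon=c_0g^2/L^2$ and $\delta=g\theta\epsilon/4$, with $c_0$ a small constant. If*

$$\mathcal N(u)\le L^2m\qquad\text{and}\qquad|\langle Yu,f\rangle|\le L\sqrt{m(y+\epsilon m)},\tag{10}$$

*then $J\ge\delta m$.*

*Proof.* Suppose $J<\delta m$. Equation (8) gives $y+\epsilon m/4\le C_1\epsilon\|u\|^2$. Hence $m\le4C_1\|u\|^2$ and $y\le C_1\epsilon m$. Equation (9) becomes

$$\frac{c_b}{4C_1}\,m\le C\left(\epsilon+\frac{L\sqrt\epsilon}{g}\right)m\le C(c_0+\sqrt{c_0})\,m,$$

which is false for small $c_0$. ∎

Note that $\delta\ge e^{-CL^2/\lambda}$. To verify the first condition in Eq. (10) for the Schrödinger equation, we use the real part of $\langle u,(H_0+gT-z)u\rangle$:

$$\|\nabla u\|^2\le\|f\|_-\|u\|_++C\mathcal Em .\tag{11}$$

We apply the lemma twice. First take $L^2=C\mathcal E$, and suppose that $\|f\|_-<\delta\|u\|_+$. Both conditions in Eq. (10) then hold, while $J\le\|f\|_-\|u\|_+<\delta m$. This contradicts the lemma. Therefore

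$$\|\mathcal Gf\|_+\le e^{C\mathcal E/\lambda}\|f\|_-,\tag{12}$$

and by Eq. (11) the same bound holds for $\|\nabla\mathcal Gf\|$ in the Schrödinger case. The bound does not deteriorate as $\eta\to0$ or as $\Lambda$ grows. A geometric series then continues $\bar G$ through the real axis. Appendix C carries this out, proving part (a) and the analyticity in part (c).

Second, take $f=\phi\otimes e^{\otimes\Lambda}$, with $\phi$ a normalized Schwartz function. The identity $1=\langle f,(H_0+gT-z)u\rangle$ and Eq. (7) give

$$1\le L_0\sqrt m,\qquad L_0=C(1+|E|+\|H_0\phi\|).$$

Because $\Pi\tau1=0$, we have $\|\Pi\tau e\|\le\epsilon$. It follows that

$$|\langle Yu,f\rangle|\le\sqrt y+\epsilon\|u\|\le2L_0\sqrt{m(y+\epsilon m)} .$$

With Eq. (11), both conditions hold for $L=CL_0$. By the lemma and Eq. (6),

$$\operatorname{Im}\langle\phi,\mathbb EG_\Lambda\phi\rangle\ge\delta/L_0^2\ge e^{-CL_0^2/\lambda}.$$

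Let $\Lambda\uparrow\mathbb Z^d$, then $\eta\to0$, and concentrate $\hat\phi$ at $p$. This is the bound on $\mathcal A$ in (b). The bound on the self-energy follows from $\operatorname{Im}\Sigma=\pi(\bar G^{-1})^\dagger\mathcal A\,\bar G^{-1}$ and $\|\bar G\|\le1/\gamma$. Integration over $|p|\le1$ gives the lower bound in (c).

Theorem 1 contains two of the four inequalities in Eq. (2). The other two say that the Weyl semimetal survives up to exponentially large lengths. They are proved in Appendix D.

The condition $\int k\ne0$ cannot simply be dropped. For $h=p$ in one dimension, a potential that is the derivative of a stationary field can be gauged away, and $\bar G$ keeps a real pole.

Our constants are not optimal. Theorem 2 establishes a relation between $\ell$ and $\rho(0)$ of the kind predicted in Ref. [6], but it does not determine the exponent, predicted to be one. We also make no statement about the conductivity or the typical density of states, which are not determined by $\bar G$.

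## Appendix A: Decomposition of the random potential

Write $\langle x\rangle=(1+x^2)^{1/2}$. Choose $r_0<\pi$ such that $\hat k\neq0$ for $|q|\le2r_0$. Take a nonzero Schwartz function $\beta_0$ with $\hat\beta_0$ supported in $|q|<r_0/2$, and set

$$b=\text{const}\cdot|\beta_0|^2*\langle x\rangle^{-d-\alpha},\qquad\int b=1 .$$

Then $b$ is bounded above and below by multiples of $\langle x\rangle^{-d-\alpha}$. Each derivative of $b$, and also $b*b$, is bounded by a multiple of $b$. Since $\hat b$ is supported in $|q|<r_0$, Poisson summation gives

$$\sum_jb_j=1,\qquad\sum_jb_j(x)b_j(x')=\int b(x-t)\,b(x'-t)\,dt .$$

This proves the first two relations in Eq. (4). It also shows that $\sum_j\omega_jb_j$ is stationary, with spectral density $|\hat b|^2$.

The function $|\hat b|^2/|\hat k|^2$ is the Fourier transform of a function bounded by $Cb$. Such functions form a Banach algebra under convolution. For a small constant $s_0$, the binomial series for

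$$\hat k_2=\hat k\,\big(1-s_0^2|\hat b|^2/|\hat k|^2\big)^{1/2}$$

therefore defines a real function $k_2$, which is bounded by a multiple of $b$, as is each of its derivatives. Spectral densities add, so $V$ has the same law as $s_0\sum_j\omega_jb_j+k_2*W$, with independent terms.

Let $Q_j$ be the unit cube at $j$, and put

$$g=s_0\sqrt\lambda,\qquad U_j=s_0^{-1}k_2*(1_{Q_j}W).$$

Sobolev duality gives $|U_j|\le R_jb_j$, with $R_j=C\|1_{Q_j}W\|_{H^{-d}}$. This norm is finite and has Gaussian tails by Fernique's theorem. Equation (3) follows with $\nu_j=1+|\omega_j|+R_j$.

In the Dirac and Schrödinger cases, the commutator bound in Eq. (4) follows from $|\nabla b|+|\nabla^2b|\le Cb$. In the long-range case the kernel of $[H_0,b]$ is at most $\varkappa(x-x')[b(x)+b(x')]$, where

$$\varkappa(x)=C\min(1,|x|)\,|x|^{-d-\alpha}.$$

This function is integrable and obeys $\varkappa*b\le Cb$. By Cauchy–Schwarz,

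$$b^{-1}|[H_0,b]u|^2\le2b\,(\varkappa*|u|)^2+C\,\varkappa*(b|u|^2).$$

Integrating and summing over translates gives the bound.

## Appendix B: Absorbing representation of a Gaussian cell

Write $\omega=a+a^\dagger$ and $\hat n=a^\dagger a$. For a real sequence $v_n$ with differences $v'_n=v_n-v_{n-1}$, define

$$A_v=i\,[\,v(\hat n)\,a-a^\dagger v(\hat n)\,],\qquad B_v=i[\omega,A_v].$$

The commutation relations give, for $\psi=\sum_n\psi_n|n\rangle$,

$$\langle\psi,B_v\psi\rangle=2\sum_{n\ge0}(v_n+nv'_n)|\psi_n|^2-2\sum_{n\ge1}\sqrt{n(n+1)}\,v'_n\operatorname{Re}(\bar\psi_{n+1}\psi_{n-1}).$$

Choose

$$v_0=0,\qquad v'_n=\frac{2\epsilon^{1-n}}{(n+1)!}\quad(n\ge1),$$

so that $v_1=1$ and $\kappa:=v_\infty\le2e^{1/\epsilon}$. In the second sum use

$$2\sqrt{n(n+1)}\,|\psi_{n+1}\psi_{n-1}|\le\epsilon n(n+1)|\psi_{n-1}|^2+\epsilon^{-1}|\psi_{n+1}|^2 .$$

The resulting coefficient of $|\psi_0|^2$ is $-2\epsilon$, and that of $|\psi_1|^2$ is $2$. For $n\ge2$ we have $\epsilon(n+2)v'_{n+1}=v'_n$ and $\epsilon^{-1}v'_{n-1}=(n+1)v'_n$. The coefficient of $|\psi_n|^2$ is then

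$$2v_n+2nv'_n-2(n+1)v'_n=2v_{n-1}\ge2 .$$

Hence

$$\tfrac12B_v\ge1-\Pi-\epsilon .\tag{B1}$$

Below, $\Theta$ denotes any quantity bounded by $e^{C/\epsilon}$. We choose $C_0$ so large that $\Theta\theta\le\epsilon/2$ at each occurrence.

Put $F=A_{\kappa-v}$. The sequence $\kappa-v_n$ decays factorially, so the Hermitian operator $F$, as well as $\omega F$ and $B_v$, has norm at most $\Theta$. A constant sequence $\kappa$ gives $B_\kappa=2\kappa$. Thus

$$F1=-i\kappa\omega,\qquad[F,\omega]=i(2\kappa-B_v).\tag{B2}$$

Since $b_j>0$, the resolvent $G_\Lambda$ is holomorphic and bounded for $\omega_j$ in the lower half-plane. We may therefore move each integration contour to $\omega-i\theta w$, with $w=\kappa+\epsilon\nu$. This multiplies the Gaussian measure of the cell by

$$\Omega=(1-i\theta\epsilon\operatorname{sgn}\omega)\,e^{i\theta\omega w+\theta^2w^2/2},\qquad\mathbb E\,\Omega=1 .$$

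Set $r=\bar\Omega-1-\theta F1$. Then $\langle1,r\rangle=0$. Taylor expansion and the Gaussian tails of $\nu$ give

$$\|\nu\,[\,r+i\theta\epsilon(\omega\nu-\operatorname{sgn}\omega)\,]\|\le\Theta\theta^2 .$$

Hence $\|\nu r\|\le C\theta\epsilon$, with $C$ independent of $\epsilon$. Define the Hermitian operator

$$M=1+\theta F+D,\qquad D=|r\rangle\langle1|+|1\rangle\langle r| .$$

By construction $M1=\bar\Omega$.

Because $F$ commutes with $R$, we have $\|\nu^s(M-1)\nu^{-s}\|\le\Theta\theta$ for $s=\pm1$, and by interpolation for $|s|\le1$. In the same norms, $S=M^{1/2}$ satisfies

$$S^{\pm1}=1\pm\tfrac12(M-1)+O(\Theta\theta^2).$$

Now define

$$e=S1,\qquad T(x)=S\,[X(x)-i\theta wb(x)]\,S^{-1}.$$

Then $\|e\|^2=\langle1,M1\rangle=1$ and $S^{-1}\bar\Omega=e$. The stated bounds on $e-1$ and $\nu e$ follow from the expansion of $S$.

Let $\widetilde G$ be the resolvent on the shifted contours, and $S_\Lambda=S^{\otimes\Lambda}$. With $\mathcal G=S_\Lambda\widetilde GS_\Lambda^{-1}$,

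$$\mathbb EG_\Lambda=\langle\bar\Omega^{\otimes\Lambda},\widetilde G\,1\rangle=\langle e^{\otimes\Lambda},\mathcal G\,e^{\otimes\Lambda}\rangle .$$

This is Eq. (6). The mapping property of $\mathcal G$ holds because $\widetilde G$ commutes with each $\nu_j$ and $S_\Lambda^{\pm1}$ preserves $\mathcal D$.

Finally, expand $T$. The operator $F$ commutes with $U$, so by Eq. (B2) the terms proportional to $\kappa$ cancel:

$$T=X-i\theta b\left(\tfrac12B_v+\epsilon\nu\right)+\tfrac12[D,X]+T',\qquad\|\nu^{-1/2}T'\nu^{-1/2}\|\le\Theta\theta^2b .$$

Also $\|[D,X]\|\le C\|\nu r\|\,b\le C\theta\epsilon b$. With Eq. (B1), this proves both parts of Eq. (5).

## Appendix C: Analytic continuation and the density of states

Let $\|u\|_*=\|u\|_++\|\nabla u\|$ in the Schrödinger case and $\|u\|_*=\|u\|_+$ otherwise. By Eq. (12) and density, $\mathcal G$ is bounded from $\|\cdot\|_-$ to $\|\cdot\|_*$.

Keeping $T$ fixed, change $(z,g,p)$ to $(z',g',p+q)$ with $|q|\le1$. The perturbation

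$$Z=(g'-g)T-(z'-z)+h(p+q)-h(p)$$

obeys $\|Zu\|_-\le C(|g'-g|+|z'-z|+|q|)\|u\|_*$. In the long-range case we keep $q$ real and replace $|q|$ by $|q|^\alpha$.

Thus $(1+\mathcal GZ)^{-1}\mathcal G$ is holomorphic in a polydisc of radius $e^{-C\mathcal E/\lambda}$, and bounded there by $e^{C\mathcal E/\lambda}$. These constants are independent of $\Lambda$ and $\eta$. We take $\eta$ much smaller than the radius. For $\operatorname{Im}z'>0$ and real $g',q$, the resolvent identity identifies this operator with $\mathcal G$ at the new parameters, so Eq. (6) applies to it.

Almost surely $V$ is continuous and grows at most logarithmically, and $H$ is essentially self-adjoint on $C_c^\infty$. For the Schrödinger equation this is the Faris–Lavine theorem, which requires $V\in L^2_{\rm loc}$ and $V\ge-C\langle x\rangle^2$ [18]. In the other cases it follows by cutting off a solution of $(H^\dagger\pm i)u=0$ with a smooth $\zeta(x/R)$, since $\|[H_0,\zeta(x/R)]\|\to0$.

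The finite-volume potentials converge locally uniformly. Hence $G_\Lambda\to G$ strongly for $\operatorname{Im}z'>0$ and real $g',q$. By Vitali's theorem the averages converge throughout the polydisc. For real $q$ the limit is multiplication by $\bar G(p+q,z',\lambda')$. This proves (a), and also continuity in $p$ in the long-range case.

It remains to control the momentum integral in $\rho$. Let $I$ be a bounded interval and $G_1=(H_0-i)^{-1}$. The identity $1=(H-i)G_1-\sqrt\lambda\,VG_1$ gives

$$\|1_I(H)\psi\|\le C_I\|1_I(H)G_1\psi\|+\sqrt\lambda\,\|1_I(H)VG_1\psi\| .$$

Iterate this inequality, square, and average by Wick's theorem. Each $G_1$ supplies a factor $\langle p\rangle^{-\alpha}$, because $\|G_1(p+q)\|\le C\langle q\rangle^\alpha\langle p\rangle^{-\alpha}$ and $\hat K$ decays rapidly. For every $s$ we obtain

$$\int_I\operatorname{tr}\mathcal A\,dE\le C_{I,s}\langle p\rangle^{-2s},$$

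uniformly in $\lambda\le\lambda_1$.

By (a), $\mathcal A$ has the bounded holomorphic extension $(2\pi i)^{-1}[\bar G(p,z,\lambda')-\bar G(p,\bar z,\bar\lambda')^\dagger]$. In particular $\|\partial_E\mathcal A\|\le C\gamma^{-2}$. Since $\mathcal A\ge0$, the integral bound implies

$$\|\mathcal A(p,E,\lambda)\|\le C_s\,\gamma^{-1}\langle p\rangle^{-s},\tag{C1}$$

with $C_s$ locally uniform in $E$ and independent of $\lambda\le\lambda_1$.

Now use the two-constants theorem. A holomorphic function bounded by $1$ on a disc, and by $t<1$ on its real diameter, is bounded by $t^\vartheta$ on the concentric disc of half the radius, for an absolute constant $\vartheta>0$. Apply it in $z$ and then in $\lambda'$. Since $s$ is arbitrary, the extension of $\mathcal A$ decays faster than any power of $p$, uniformly on a smaller polydisc. Its momentum integral is holomorphic, which proves (c).

## Appendix D: Weak disorder at the Weyl node

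We first control perturbation theory to an order proportional to $1/\lambda$, at an exponentially small imaginary energy. Elgart [19] used such an expansion for Lifshitz tails. We then pass to the real axis.

Let $P=(p,\eta)$ and $G_0(P)=(\sigma\cdot p-i\eta)^{-1}$. This function is odd in $P$, with $\|G_0\|=|P|^{-1}$ and $\|\nabla_PG_0\|\le|P|^{-2}$.

A diagram of order $n$ is a pairing of $2n$ points on a line. Each pair carries a momentum $q_i$, integrated with weight $\hat K(q_i)/(2\pi)^3$. Each segment carries $G_0(p_e,\pm\eta)$. We allow one segment to be *marked*. It then carries any matrix of norm at most $1+|P_e|^{-2}$.

Consider first a skeleton of order $s$, that is, a self-energy diagram in which no proper interval is paired within itself. We claim that, for any choice of marked segment $*$,

$$\int\prod_i\hat K(q_i)\,d^3q_i\;\big(1+|p_*|^{-2}\big)\prod_{e\ne*}|p_e|^{-1}\le C_2^s .\tag{D1}$$

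Contract each pair to a vertex, and close the line with one extra edge. The line is then an Euler circuit, so it crosses every cut an even number of times. A cut with two edges would isolate a self-paired interval. Hence every cut has at least four edges, and a partition of the vertices into $t\ge2$ classes is crossed by at least $2t$ edges.

Delete the extra edge and the marked edge. At least $2(t-1)$ crossing edges remain for every partition. By the Nash-Williams–Tutte theorem [20], this condition guarantees two edge-disjoint spanning trees $\mathcal T_1,\mathcal T_2$. They use all $2s-2$ remaining edges.

By Cauchy–Schwarz, the integral in Eq. (D1) is at most the geometric mean, over $l=1,2$, of

$$\int\prod_i\hat K(q_i)\,d^3q_i\prod_{e\in\mathcal T_l\cup\{*\}}\big(1+|p_e|^{-2}\big).$$

These $s$ edges form the complement of a spanning tree. Their momenta are therefore $p$ plus linearly independent integer combinations of the $q_i$.

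Use $1+|p|^{-2}\le2+|p|^{-2}1_{|p|<1}$ and expand the product. In each term, complete the singular momenta to a set of integration variables by adding some of the $q_i$. The determinant of this change of variables is a nonzero integer. The singular factors and the $\hat K$ of the added variables are integrable, and the other factors $\hat K$ are bounded. This proves Eq. (D1).

Next we show that an irreducible self-energy diagram $\Sigma$ of order $n$ has a constant $\mu\le e^{-2}C_3^n$ such that

$$\|\Sigma\|\le\mu\quad\text{if marked},\qquad\|\nabla_P\Sigma\|\le\mu\quad\text{if unmarked}.$$

An unmarked $\Sigma$ has an odd number of segments, so it is odd in $P$. The second bound then implies $\|\Sigma\|\le\mu|P|$.

Write $\Sigma$ as a skeleton of order $s$ with $r$ irreducible insertions on its segments, and argue by induction. Each unmarked insertion cancels one propagator, up to its constant $\mu_i$. A dressed segment is thus bounded by the product of its $\mu_i$ times $|P_e|^{-1}$, or times $1+|P_e|^{-2}$ if it contains the mark. Differentiating an unmarked diagram produces at most $2s+2r$ terms of the marked kind. By Eq. (D1),

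$$\mu\le(2s+2r)\,C_2^s\prod_i\mu_i\le e^{2s+2r}C_2^s\prod_i\mu_i .$$

This closes the induction with $C_3=e^4C_2$, taking $C_2\ge1$.

Consequently a full diagram of order $n$, including its external propagators, is bounded by $C^n/|P|$, and its gradient by $C^n/|P|^2$. If it is marked, it is bounded by $C^n(1+|P|^{-2})$. There are at most $n^n$ pairings.

Now expand

$$G(i\eta)=\sum_{l<2N}G_0(-\sqrt\lambda\,VG_0)^l+\lambda^N(G_0V)^N\,G(i\eta)\,(VG_0)^N .$$

The average $\mathbb E\|(VG_0)^N\phi\|^2$ is a sum of diagrams whose marked middle segment carries the identity. The averaged remainder therefore has norm at most $2\eta^{-3}(C\lambda N)^N$. Choose

$$N=\lfloor1/(eC\lambda)\rfloor,\qquad\eta=e^{-N/5}.$$

For small $\lambda$ the remainder is at most $\eta$, and $\sum_{1\le n<N}(C\lambda n)^n=O(\lambda)$. Taking the adjoint of each order reverses the sign of $\eta$, so the gradient bound controls its imaginary part. Thus

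$$\|\bar G(p,i\eta)-G_0(P)\|\le\frac{C\lambda}{|P|}+\eta,\qquad\|\operatorname{Im}\bar G(p,i\eta)\|\le\frac{C\eta}{p^2}+\eta .\tag{D2}$$

Let $\psi$ be supported in $|x|\le r$, where $1\le r\le1/\eta$. Hardy's inequality gives $\||p|^{-1}\psi\|\le2r\|\psi\|$. Hence

$$\mathbb E\|G(i\eta)\psi\|^2=\eta^{-1}\operatorname{Im}\langle\psi,\bar G(i\eta)\psi\rangle\le Cr^2\|\psi\|^2 .\tag{D3}$$

To reach the real axis, take $z=i\eta'$ with $0<\eta'<\eta$ and write

$$G(z)-G(i\eta)=(z-i\eta)\,G(i\eta)^2+(z-i\eta)^2\,G(i\eta)G(z)G(i\eta).$$

For a normalized $\phi$ supported in $|x|\le r$, Eq. (D3) bounds the averaged matrix element of the first term by $C\eta r^2$.

For the second term, put $\beta(x)=b(\eta x/C_4)$, with $C_4$ so large that $|\nabla\log\beta|\le\eta$. The support of $\hat\beta$ lies where $|\hat k|$ is bounded below. So $\beta=k*\varphi$ with $\|\varphi\|^2\le C\eta^{-3}$.

Shift the white noise by $-i\eta^{3/2}\varphi$. The Gaussian weight changes by a factor of modulus $e^{\eta^3\|\varphi\|^2/2}\le C$. The Hamiltonian becomes $H-it\beta$, with $t=\sqrt\lambda\,\eta^{3/2}$. Its resolvent $G_t$ satisfies

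$$\|\beta^{1/2}G_t(z)\beta^{1/2}\|\le1/t,\qquad\|\beta^{-1/2}G_t(i\eta)\phi\|\le4\|G(i\eta)\beta^{-1/2}\phi\| .$$

The first bound follows by taking the imaginary part of the equation for $G_t$. The second is a Combes–Thomas estimate [21]. Conjugation by $\beta^{-1/2}$ perturbs $H$ by at most $\eta/2$, which costs a factor of 2, and removing $t\beta\le\eta$ costs another. The same estimate holds for the adjoint.

Since $\beta^{-1/2}\le C$ on the support of $\phi$, Eq. (D3) bounds the second term by $C\eta^2r^2/t$. Letting $\eta'\to0$, we obtain

$$|\langle\phi,[\bar G(i0)-\bar G(i\eta)]\phi\rangle|\le C(\eta/\lambda)^{1/2}r^2 .\tag{D4}$$

For the lower bound on $\ell$, fix a smooth normalized spinor $\phi_0$, supported in the unit ball, with $\langle\phi_0,(\sigma\cdot p)^{-1}\phi_0\rangle\ne0$. Take $\phi=r^{-3/2}\phi_0(x/r)$ with $r=\eta^{-1/4}$. For small $\lambda$, Eq. (D2) gives $|\langle\phi,\bar G(i\eta)\phi\rangle|\ge cr$. The error in Eq. (D4) is only $C\lambda^{-1/2}$. Therefore

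$$\ell\ge\sup_p\|\bar G(p,i0)\|\ge c\,\eta^{-1/4}\ge e^{c/\lambda}.$$

For the upper bound on $\rho(0)$, put $Q=\eta^{-1/12}$. Take $\phi=Q^{3/2}\zeta(Qx)$ times either basis spinor, where $\zeta\ge0$ is a normalized bump in the unit ball. Then $|\hat\phi|^2\ge cQ^{-3}$ for $|p|\le Q$. Equations (D3) and (D4) with $r=1$, together with $\mathcal A\ge0$, give

$$\int_{|p|\le Q}\operatorname{tr}\mathcal A(p,0)\,d^3p\le CQ^3(\eta/\lambda)^{1/2}=C\lambda^{-1/2}\eta^{1/4}.$$

By Eq. (C1), the momenta $|p|>Q$ contribute at most $C_s\gamma^{-1}Q^{3-s}$. Both $\gamma^{-1}$ and $Q$ are exponential in $1/\lambda$, so a fixed large $s$ makes this contribution smaller than $\eta$ for small $\lambda$. Hence $\rho(0)\le e^{-c/\lambda}$, which completes the proof of Theorem 2.
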